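\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Spectral dichotomy on the strip]{Spectral dichotomy for one-frequency quasi-periodic operators on the strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Avila's spectral dichotomy from scalar Schr\"odinger operators to analytic one-frequency operators with Hermitian matrix-valued potentials of any size. For every irrational frequency, a typical potential has at most countably many critical energies. For frequencies with $\beta(\alpha)=0$, the spectrum is purely absolutely continuous on the subcritical energies, for every potential and every phase. Together with the localization theorem of Han and Schlag, this shows that a typical operator has no singular continuous spectrum, and that its extended and localized states occupy disjoint relatively open parts of the spectrum. There is no assumption on the size of the potential.
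\end{abstract}

\maketitle

\section{Introduction}

An electron in a ladder, a bilayer or a wire with several orbitals can travel through several channels. If the material is modulated with an incommensurate period, each channel may on its own be metallic or insulating. It is then natural to ask what the coupled system does. Physicists expect, following Mott, that extended and localized states cannot stably share an energy. On the other hand, numerical work on coupled chains finds a whole phase of states which are neither \cite{LCGG}.

For a single channel the answer is known. Avila's global theory \cite{A15} divides the spectrum of an analytic one-frequency Schr\"odinger operator into subcritical, critical and supercritical energies, and shows that critical energies are typically absent. Subcritical energies carry absolutely continuous (AC) spectrum by the almost reducibility theorem \cite{A10,A23}, see also \cite{G24,HS1}. Supercritical energies carry localized states for almost every frequency \cite{BG}. This is the \emph{spectral dichotomy}: a typical operator has no singular continuous spectrum.

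With several channels, localization is known at large coupling \cite{BJ,K17} and, more generally, wherever no Lyapunov exponent (LE) vanishes \cite{HS2}. Kotani and Simon \cite{KS} identified the support of the AC spectrum with the set where some LE vanishes, but this says nothing about singular spectrum on that set. AC spectrum has been obtained at weak coupling from reducibility \cite{HY,BGW}, and pure absolute continuity for some classes of finite-range operators from subordinacy theory \cite{WXZ2}. The dynamics on the bundle of vanishing exponents has recently been studied in \cite{GJ,WXZ,LXZ,LWYZ}. To our knowledge, it has remained open whether the dichotomy holds for two or more channels. There is a new obstacle: in the direct sum of a metal and an insulator, an LE vanishes at energies where localized states are present.

Our starting point is the treatment of a moir\'e bilayer by Becker, Ge and Wittsten \cite{BGW}. They move the phase of the matrix-valued cocycle into the complex plane, where the channels separate, and return to the real axis by the convexity and quantization theorems of Avila, Jitomirskaya and Sadel \cite{AJS}. With large imaginary phases this bounds all LEs from below at strong coupling. We use small imaginary phases, and vary the potential while the channels are separated.

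\smallsection{Notation}
We write $\TT=\RR/\ZZ$ and $e_n(z)=e^{2\pi inz}$, and $\|s\|_\TT$ for the distance from $s$ to $\ZZ$. All functions of $z$ are $1$-periodic, and $f=\sum f_ne_n$ is the Laurent expansion on a horizontal strip. We put $\Ad(A)X=AXA^{-1}$. If $q$ is the denominator of a convergent of $\alpha$, then $q'$ is the next one, and $\beta(\alpha)=\limsup q^{-1}\log q'$. Almost every $\alpha$ has $\beta(\alpha)=0$.

\subsection{Main results and organization of the article}

Fix $d\ge1$, $h>0$ and $B\in\mathrm{GL}(d,\CC)$. Let $\mathcal V$ be the real Banach space of $d\times d$ matrix functions that are holomorphic for $|\im z|<h$, continuous up to the boundary, and Hermitian on $\RR$. For $V\in\mathcal V$, irrational $\alpha$ and $x\in\TT$, consider
\begin{equation}\label{eq:H}
(H\psi)_n=B\psi_{n+1}+B^*\psi_{n-1}+V(x+n\alpha)\psi_n
\end{equation}
on $\ell^2(\ZZ;\CC^d)$. Its spectrum $\Sigma$ does not depend on $x$. The Dirac--Harper model of \cite{BGW} is of this form with $d=4$.

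We split $\Sigma$ into subcritical, critical and supercritical energies in Definition \ref{def:regimes}. For $d=1$ this is Avila's classification. Call a subset of $\mathcal V$ \emph{thin} if countably many real-analytic hypersurfaces cover it. Thin sets are meagre, and they are null for every Gaussian measure of full support.

Theorem \ref{theo:crit} states that for every irrational $\alpha$ and every $V$ outside a thin set, there are at most countably many critical energies. Theorem \ref{theo:AC} states that if $\beta(\alpha)=0$, then the spectrum is purely AC on the subcritical energies, for all $V$ and $x$. The dichotomy for \eqref{eq:H} follows in Theorem \ref{theo:dich}.

Two limitations should be stated at once. We prove that the critical set is typically countable, which is all the dichotomy needs; we do not prove that it is typically empty, as it is for $d=1$. Also, ``typical'' refers to Hermitian potentials. Theorem \ref{theo:AC} covers real symmetric potentials, but Theorem \ref{theo:crit} makes no assertion about that subspace when $d\ge2$.

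\smallsection{Outline of article}
\begin{itemize}
\item In Section \ref{sec:basic} we complexify the LEs and define the three regimes.
\item In Section \ref{sec:crit} we show that critical energies satisfy nontrivial analytic equations, and prove Theorem \ref{theo:crit}.
\item In Section \ref{sec:AC} we prove Theorem \ref{theo:AC}.
\item In Section \ref{sec:MIT} we deduce the dichotomy and discuss examples.
\end{itemize}

\section{Basic properties of the model}\label{sec:basic}

\subsection{The cocycle}
In the variables $\Psi_n=(\psi_n,B^*\psi_{n-1})$ the equation $H\psi=E\psi$ reads $\Psi_{n+1}=A_{V-E}(x+n\alpha)\Psi_n$, where
\[
A_V=R\,e^{\nn(V)},\qquad R=\begin{pmatrix}0&-B^{-1}\\B^*&0\end{pmatrix},\qquad \nn(W)=\begin{pmatrix}0&0\\W&0\end{pmatrix}.
\]
Thus $A_{V+W}=A_Ve^{\nn(W)}$ and $|\det A_V|=1$. We write $A^{(n)}(z)=A(z+(n-1)\alpha)\cdots A(z)$ for the iterates of a cocycle $A$. Put
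\[
\Omega=\begin{pmatrix}0&-I\\I&0\end{pmatrix},\qquad X^\ddagger=\Omega^{-1}X^*\Omega .
\]
We call $X$ \emph{$\Omega$-self-adjoint} if $X^\ddagger=X$. The traceless $X$ with $X^\ddagger=-X$ form a real form $\mathfrak s$ of $\mathfrak{sl}(2d,\CC)$, and $\nn(w)\in\mathfrak s$ for Hermitian $w$. For $V\in\mathcal V$ we have
\begin{equation}\label{eq:herm}
A_V(\bar z)^*\,\Omega\,A_V(z)=\Omega .
\end{equation}

\subsection{Complexification of LEs}
Let $L_1(V,y)\ge\dots\ge L_{2d}(V,y)$ be the LEs of $x\mapsto A_V(x+iy)$, and let $L^j=L_1+\dots+L_j$. Then $L^0=L^{2d}=0$, and \eqref{eq:herm} gives
\begin{equation}\label{eq:sym}
L_j(V,-y)=-L_{2d+1-j}(V,y),\qquad L^j(V,-y)=L^{2d-j}(V,y).
\end{equation}
We use the following results of \cite[Theorems 1.2--1.5 and Section 6]{AJS}.
\begin{itemize}
\item[(A1)] Each $L_j(V,y)$ is continuous in $V$.
\item[(A2)] Each $L^j(V,\cdot)$ is convex and piecewise affine, with slopes in $\frac{2\pi}{(2d)!}\ZZ$.
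\item[(A3)] If $L_j>L_{j+1}$ at height $y$ and $L^j$ is affine near $y$, then the cocycle at that height has a dominated splitting whose dominating bundle has rank $j$. Dominated splittings persist under small complex perturbations, and their projections are holomorphic in $z$ and in the potential.
\end{itemize}
A holomorphic vector bundle over an annulus is trivial. If it is invariant and $M$ is the cocycle in a holomorphic frame, then the sum of the LEs on it is $\int\log|\det M(x+iy)|\,dx$. This sum is therefore affine in $y$, with slope in $2\pi\ZZ$.

\begin{defi}\label{def:regimes}
An energy $E\in\Sigma$ is \emph{supercritical} if $L_d(V-E,0)>0$. Otherwise let $2k\ge2$ be the number of LEs that vanish at $y=0$; we call these LEs \emph{central}. Then $E$ is \emph{subcritical} if $L^j(V-E,\cdot)$ is affine near $y=0$ for all $d-k\le j\le d+k$, and \emph{critical} if not. We call $V$ itself subcritical or critical if the energy $0$ is.
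\end{defi}

Off the spectrum $L_d>0$, because the Green's function decays exponentially. Note that the definition allows the central LEs to have a nonzero slope.

\begin{lemm}\label{lem:open}
Let $V_0$ be subcritical with $2k$ central LEs. There are $\varepsilon>0$ and $\omega\in\mathbb Q$ such that, for all $V\in\mathcal V$ near $V_0$ and $d-k<j\le d+k$,
\[
L_j(V,y)=L_j(V,0)+2\pi\omega y,\qquad |y|\le\varepsilon,
\]
and $L^{d-k}(V,\cdot)$ is affine on $[-\varepsilon,\varepsilon]$. In particular, the subcritical energies are relatively open in $\Sigma$.
\end{lemm}

\begin{proof}
Near $y=0$ the central LEs of $V_0$ are linear, and they are ordered for both signs of $y$. Hence they all equal $2\pi\omega y$, and $\omega\in\mathbb Q$ by (A2). Let $d-k\le j\le d+k$ and let $L^j(V_0,\cdot)$ be affine on $[-2\varepsilon,2\varepsilon]$. By (A1), the chords of $L^j(V,\cdot)$ over $[-2\varepsilon,-\varepsilon]$ and $[\varepsilon,2\varepsilon]$ have nearly the same slope as $L^j(V_0,\cdot)$. By (A2), $L^j(V,\cdot)$ has exactly this slope on $[-\varepsilon,\varepsilon]$. Finally, $V$ has at most $2k$ central LEs by (A1).
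\end{proof}

\begin{lemm}\label{lem:first}
Let $P_V$ be the projection onto one bundle of a dominated splitting near height $y$, along the other bundles. The sum $\Lambda(V)$ of the LEs on this bundle at height $y$ is real-analytic in $V$, and
\[
\frac{d}{dt}\Big|_{t=0}\Lambda(V+tW)=\re\int_\TT\tr\big(P_V\,\nn(W)\big)(x+iy)\,dx .
\]
\end{lemm}

\begin{proof}
Let $U$ be a holomorphic frame of the bundle for $V$, and let $P_t=P_{V+tW}$. Define $M_t$ by $A_{V+tW}P_tU=(P_tU)(\cdot+\alpha)M_t$. Then $\Lambda=\int\log|\det M_t|$, which is analytic. Differentiate at $t=0$, apply $P_0(\cdot+\alpha)$, and use $P_0\dot P_0P_0=0$. This gives $U(\cdot+\alpha)\dot M_0=A_VP_0\nn(W)U$, so $\tr(M_0^{-1}\dot M_0)=\tr(P_0\nn(W))$.
\end{proof}

\section{Critical energies of typical potentials}\label{sec:crit}

\begin{theo}\label{theo:crit}
Let $\alpha$ be irrational. For all $V\in\mathcal V$ outside a thin set, the set of critical energies is at most countable.
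\end{theo}

At a small height $y>0$ the central LEs split into blocks according to their slopes. A critical potential with prescribed slopes satisfies an analytic equation for the sum of the LEs in one block. We must show that this equation is not an identity. For $d=1$, Avila \cite{A15} did so by observing that a vanishing first variation continues invariant objects across the real axis. We use the same observation. For $d\ge2$ it is not enough, since in a direct sum the central bundle does continue. The second variation supplies the missing information.

\subsection{Preliminaries}
Let $\mathcal S=\{y_1<\im z<y_2\}$ with $0<y_1<y_2<h$. A holomorphic matrix function $f$ on $\mathcal S$ is \emph{symmetric} if $f_{-n}=f_n^\ddagger$ for all $n$. For scalar functions, $\ddagger$ means complex conjugation. The coefficients $f_{-n}$, $n>0$, decay at every exponential rate below $2\pi y_2$. Hence $f$ is symmetric if and only if it extends holomorphically to $|\im z|<y_2$ with $f(x)^\ddagger=f(x)$ on $\RR$.

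For $n\ge0$ and a constant Hermitian $w$, put
\[
s_{n,w}(z)=\Ad\big(A_V^{(n)}(z)\big)^{-1}\nn(w).
\]
These functions are holomorphic for $|\im z|<h$ and take values in $\mathfrak s$ on $\RR$. Let $\mathcal G$ be the set of $V\in\mathcal V$ for which the matrices $s_{n,w}(0)$ span $\mathfrak{sl}(2d,\CC)$.

\begin{lemm}\label{lem:span}
The set $\mathcal G$ is open and dense.
\end{lemm}

\begin{proof}
Openness is clear. Let $\Gamma$ be the monoid generated by the matrices $Re^{\nn(w)}$ with $w$ Hermitian. Let $\mathfrak n$ and $\mathfrak n^+$ be the complex lower left and upper right blocks. The span $\mathfrak i$ of the spaces $\Ad(g)^{-1}\mathfrak n$, $g\in\Gamma$, is invariant under $\Ad(\Gamma)^{-1}$, hence under the group generated by $\Gamma$. This group contains $e^{\nn(w)}$ and $Re^{\nn(w)}R^{-1}$. So $\mathfrak i$ is invariant under brackets with $\mathfrak n$ and $\Ad(R)\mathfrak n=\mathfrak n^+$, which generate $\mathfrak{sl}(2d,\CC)$. Since this Lie algebra is simple, it equals $\mathfrak i$.

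Now choose $N$ and Hermitian values $V(0),\dots,V((N-1)\alpha)$ that maximize the dimension of the span of the $s_{n,w}(0)$ with $n\le N$. No continuation of this finite sequence enlarges the span. The span therefore contains $\Ad(A_V^{(N)}(0))^{-1}\mathfrak i=\mathfrak{sl}(2d,\CC)$. Thus some minor is a nonzero polynomial in these $N$ values. The evaluation map from $\mathcal V$ to these values is onto, which gives density.
\end{proof}

\begin{lemm}\label{lem:extend}
Let $V\in\mathcal G$. Let $\Phi(z)$, $z\in\mathcal S$, be a holomorphic family of linear maps from $\mathfrak{sl}(2d,\CC)$ to $\CC$ or to the $2d\times2d$ matrices. Assume
\begin{equation}\label{eq:equiv}
\Phi(z+\alpha)\Ad(A_V(z))=\varrho(z)\Phi(z),
\end{equation}
where $\varrho=1$ in the first case and $\varrho=\Ad(A_V)$ in the second. If $\Phi\,\nn(w)$ is symmetric for all Hermitian $w$, then $\Phi X$ is symmetric for all $X\in\mathfrak s$.
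\end{lemm}

\begin{proof}
By \eqref{eq:equiv},
\[
\Phi(z)s_{n,w}(z)=\varrho^{(n)}(z)^{-1}\Phi(z+n\alpha)\nn(w),
\]
and the right side is symmetric. Choose $4d^2-1$ of the $s_{n,w}$ that form a basis at $z=0$. Cramer's rule extends $\Phi$ meromorphically to $|\im z|<y_2$. The extension satisfies \eqref{eq:equiv}, so its poles are invariant under $z\mapsto z+\alpha$. Poles are isolated, so there are none. For real $x$ near $0$ the chosen sections form a real basis of $\mathfrak s$. Hence $(\Phi(x)X)^\ddagger=\Phi(x)X$ for such $x$, and by analyticity for all real $x$.
\end{proof}

\subsection{First and second variation}
Let $V_0\in\mathcal V$ have $2k\ge2$ central LEs. Choose $\varepsilon$ so small that all $L_j(V_0,\cdot)$ are affine on $[0,\varepsilon]$. Since they are ordered, any two of them either coincide on $[0,\varepsilon]$ or differ at every point of $(0,\varepsilon)$. Put $j_1=d-k$, and let $j_1<j\le j_2$ be the indices of the LEs that coincide with
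\[
L_{j_1+1}(V_0,y)=2\pi\omega y,\qquad 0\le y\le\varepsilon .
\]

Take $\mathcal S=\{\varepsilon/3<\im z<2\varepsilon/3\}$ and $y_0=\varepsilon/2$. By (A3), for $V$ in a ball $\mathcal U$ around $V_0$ there is a dominated splitting on $\mathcal S$ with projections
\[
I=P^u+P+P^s
\]
of ranks $j_1$, $j_2-j_1$ and $2d-j_2$. The outer two may vanish. By Lemma \ref{lem:first} the function
\begin{equation}\label{eq:delta}
\delta(V)=L^{j_2}(V,y_0)-L^{j_1}(V,y_0)-2\pi(j_2-j_1)\omega y_0
\end{equation}
is real-analytic on $\mathcal U$.

\begin{prop}\label{prop:nondeg}
If $\delta$ vanishes identically on $\mathcal U$, then $V_0$ is subcritical.
\end{prop}

\begin{proof}
\emph{Step 1: $P$ is symmetric for $V\in\mathcal U\cap\mathcal G$.} Let $w$ be Hermitian and put $f=i\tr(P\nn(w))$. Apply Lemma \ref{lem:first} to $W=\varphi w$, where $\varphi$ is a real trigonometric polynomial. It gives $\im\int(f\varphi)(x+iy_0)\,dx=0$ for all such $\varphi$, that is, $f_{-n}=\overline{f_n}$. Lemma \ref{lem:extend} applies to $\Phi X=i\tr(PX)$. Since $\tr P$ is a real constant, $P$ extends to $|\im z|<2\varepsilon/3$. On $\RR$, the number $\tr(PX)$ is imaginary for all $X\in\mathfrak s$, so $P^\ddagger=P$.

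\emph{Step 2: the second variation.} Fix $V\in\mathcal U\cap\mathcal G$. Let $Z_W$ be the derivative of $P$ in the direction $W$, extended complex-linearly to all matrix trigonometric polynomials $W$. Since $\mathcal G$ is open, Step 1 can be differentiated, and
\begin{equation}\label{eq:Zsym}
(Z_W)_m^\ddagger=(Z_{W^*})_{-m},\qquad W^*(z):=W(\bar z)^* .
\end{equation}
On the line $\im z=y_0$ define $\mathcal Tg(z)=\Ad(A_V(z-\alpha))g(z-\alpha)$. Differentiating the invariance of $P$ gives
\begin{equation}\label{eq:coh}
Z_W=\mathcal T\big(Z_W+[\nn(W),P]\big).
\end{equation}
Both $Z_W$ and $[\nn(W),P]$ are off-diagonal with respect to $P$. An off-diagonal $g$ is the sum of
\[
g^+=P^ugP+PgP^s\qquad\text{and}\qquad g^-=P^sgP+PgP^u .
\]
By domination, $\mathcal T^{-n}g^+$ and $\mathcal T^ng^-$ decay exponentially as $n\to+\infty$.

Fix a constant Hermitian $w$, put $g=[\nn(w),P]$, and define for $|\lambda|=1$
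\[
F(\lambda)=\sum_{n\ge1}\lambda^n\mathcal T^ng^--\sum_{n\le0}\lambda^n\mathcal T^ng^+ .
\]
We have $\mathcal Te_\ell=e^{-2\pi i\ell\alpha}e_\ell\mathcal T$. Hence the unique off-diagonal solution of \eqref{eq:coh} for $W=e_\ell w$ is $Z_W=e_\ell F(e^{-2\pi i\ell\alpha})$. Now \eqref{eq:Zsym} says that
\[
F(\lambda)_m^\ddagger=F(\bar\lambda)_{-m}\quad\text{for all }m
\]
when $\lambda=e^{-2\pi i\ell\alpha}$. These $\lambda$ are dense in the circle and $F$ is continuous, so the identity holds for all $|\lambda|=1$. Averaging over $\lambda$ leaves only the term $n=0$. Therefore $g^+$ is symmetric.

\emph{Step 3: the outer projections continue.} We have $g^+=\Phi\,\nn(w)$ for
\[
\Phi X=P^uXP-PXP^s ,
\]
and $\Phi$ satisfies \eqref{eq:equiv}. By Lemma \ref{lem:extend}, $\Phi X$ is symmetric for all $X\in\mathfrak s$. So $P^uXP=(\Phi X)P$ extends to $|\im z|<2\varepsilon/3$ for all traceless $X$, and trivially for $X=I$. As $P$ vanishes nowhere, $P^u$ extends, and so does $P^s$. For $X\in\mathfrak s$ we have on $\RR$
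\[
-PX(P^u)^\ddagger=\big((\Phi X)P\big)^\ddagger=P\,\Phi X=-PXP^s .
\]
The two outer expressions are linear in $X$ and vanish for $X=I$, so they agree for all matrices $X$. Thus $(P^u)^\ddagger=P^s$ on $\RR$, or equivalently
\begin{equation}\label{eq:us}
(P^u_m)^\ddagger=P^s_{-m}\quad\text{for all }m .
\end{equation}

\emph{Step 4: conclusion.} Since $\mathcal G$ is dense, \eqref{eq:us} holds at $V_0$ by continuity. So at $V_0$, too, $P^u$ and $P^s$ extend to invariant projections on $|\im z|<2\varepsilon/3$, with $P^u(\bar z)^\ddagger=P^s(z)$. Their ranks agree, which gives $j_2=d+k$. Hence all central LEs equal $2\pi\omega y$ for small $y\ge0$, and by \eqref{eq:sym} also for small $y\le0$.

Let $\Lambda^u(y)$ and $\Lambda^s(y)$ be the sums of the LEs on the two extended bundles. They are affine for $|y|<2\varepsilon/3$. For $y\ge0$ they equal $L^{j_1}$ and $-L^{j_2}$, because this is so on $\mathcal S$. The form $\Omega$ pairs the range of $P^u(\bar z)$ nondegenerately with the range of $P^s(z)$, and it is invariant by \eqref{eq:herm}. So for small $y\ge0$, by \eqref{eq:sym},
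\[
\Lambda^u(-y)=-\Lambda^s(y)=L^{j_2}(V_0,y)=L^{j_1}(V_0,-y).
\]
Thus $L^{d-k}(V_0,\cdot)=\Lambda^u$ is affine near $0$. Adding the central LEs one at a time shows that $V_0$ is subcritical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:crit}]
The \emph{type} of a critical potential consists of $k$ and the right derivatives of all $L^j$ at $y=0$. There are countably many types by (A2).

Let $V_0$ be critical, and let $V\in\mathcal U$ be critical of the same type. For $j=j_1,j_2$, the slope of $L^j(V,\cdot)$ on $\mathcal S$ lies in $2\pi\ZZ$ and is continuous in $V$, so it equals that of $V_0$. This is also the right derivative of $L^j(V,\cdot)$ at $0$. By convexity, $L^j(V,\cdot)$ is affine on $[0,y_0]$. Since $L^{j_1}(V,0)=L^{j_2}(V,0)$, we get $\delta(V)=0$. By Proposition \ref{prop:nondeg}, $\delta\not\equiv0$.

The space $\mathcal V$ is separable. Hence the critical potentials are covered by countably many sets $\mathcal Z_i=\{\delta_i=0\}$, where $\delta_i\not\equiv0$ is real-analytic on a ball $\mathcal U_i$. Each $\mathcal Z_i$ is thin. Indeed, at any zero some iterated directional derivative of $\delta_i$, possibly of order zero, vanishes and has nonzero differential; the directions can be taken from a fixed countable dense set.

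Suppose that $V$ has uncountably many critical energies. Then for some $i$ the function $E\mapsto\delta_i(V-E)$ has uncountably many zeros. It therefore vanishes on the open interval $\{E:V-E\in\mathcal U_i\}$. Hence $V$ lies in the thin set $\bigcup_i\bigcup_{E\in\mathbb Q}(\mathcal Z_i+E)$.
\end{proof}

\section{Subcritical energies and AC spectrum}\label{sec:AC}

\begin{theo}\label{theo:AC}
Let $\beta(\alpha)=0$. For every $V\in\mathcal V$ and $x\in\TT$, the spectral measures of $H$ restricted to the subcritical energies are absolutely continuous.
\end{theo}

As in Avila's proof for the almost Mathieu operator \cite{A08}, we cover the resonant energies by few short intervals and bound their mass by a H\"older estimate. With more than two central directions no rotation number detects the resonances. We locate them instead through the zeros of polynomials in the energy.

\subsection{Preliminaries}
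Fix $V$ and $x$. For $E$ in a bounded set with $\eta=\im E>0$, define on $\ell^2(\ZZ;\CC^{2d})$
\[
(T_E\Psi)_{n+1}=A_{V-E}(x+n\alpha)\Psi_n .
\]
The equation $(1-T_E)\Psi=(g^1,g^2)$ is equivalent to
\[
\Psi_n=(\psi_n,B^*\psi_{n-1}+g^2_n),\qquad ((H-E)\psi)_n=Bg^1_{n+1}-g^2_n .
\]
Multiplying the weights of $T_E$ by numbers of modulus one amounts to conjugating $T_E$ by a scalar diagonal unitary. Hence
\begin{equation}\label{eq:res}
\|(\lambda-T_E)^{-1}\|\le C/\eta\qquad(|\lambda|=1).
\end{equation}
Let $\mathsf P(E)$ be the Riesz projection of $T_E$ for the unit disc. By the same gauge invariance, $\mathsf P(E)$ is the block diagonal part of $(1-T_E)^{-1}$. Its upper right corner at the site $n$ is therefore $-(H-E)^{-1}(n,n)$. So if $\mu$ is the spectral measure of a unit vector supported at one site,
\begin{equation}\label{eq:borel}
\Big|\int\frac{d\mu(s)}{s-E}\Big|\le\|\mathsf P(E)\|\le C/\eta .
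\end{equation}
It suffices to treat such $\mu$.

Let $E_0$ be subcritical with $r=2k$ central LEs. By (A3), for complex $E$ near $E_0$ and $|\im z|\le\varepsilon$ there is a holomorphic dominated splitting with projections $P^u,P^c,P^s$, where $P^c$ has rank $r$. On $\RR$ the outer bundles are uniformly expanded and contracted. Let $M(E,z)\in\mathrm{GL}(r,\CC)$ be the cocycle on the central bundle in a holomorphic frame.

Let $K$ be the set of $E$, in a small compact interval around $E_0$, at which all $r$ LEs of $M(E,\cdot)$ vanish on $\RR$. It is compact by (A1). Countably many such sets cover the subcritical energies, so it suffices to show that $\mu|_K$ is AC.

By Lemma \ref{lem:open}, for $E\in K$ all LEs of $M$ at height $y$ equal $2\pi\omega y$. Choose $l\in\mathbb N$ with $l\omega\in\ZZ$. Replace $\alpha$ by $\alpha/l$, $x$ by $x/l$, and the cocycle $A(z)$ by $e_{l\omega}(z)A(lz)$. This preserves $\beta(\alpha)=0$ and changes neither \eqref{eq:res} nor $\mathsf P(E)$. After shrinking $\varepsilon$, we may thus assume that all LEs of $M(E,\cdot)$ vanish for $E\in K$ and $|y|\le\varepsilon$. The uniform subadditive ergodic theorem \cite{F97}, the maximum principle and the compactness of $K$ now show that for every $\rho>0$ there is $n_0$ with
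\begin{equation}\label{eq:subexp}
\|M^{(n_0)}(E,z)^{\pm1}\|\le e^{\rho n_0/4}\qquad(E\in K,\ |\im z|\le\varepsilon).
\end{equation}

From now on $q\to\infty$ through the denominators of the convergents $p/q$ of $\alpha$. We use that $\|n\alpha\|_\TT>1/(2q)$ for $0<|n|<q$, and that the points $n\alpha$, $0\le n<q$, leave no gap longer than $2/q$. A quantity is \emph{moderate} if it is at most $e^{o(q)}$, and \emph{negligible} if it is at most $e^{-cq}$ for some $c>0$ and all large $q$. We write $f\approx g$ if $f-g$ is negligible.

\subsection{Almost reducibility of the central cocycle}
We need an almost reducibility statement that is holomorphic in the energy. The idea of obtaining almost reducibility from the decay of a Green's function in Fourier space goes back to Avila and Jitomirskaya \cite{AJ}; see also \cite{G24,HS1}.

\begin{prop}\label{prop:AR}
Let $E_q\in K$ be given for infinitely many $q$. Along a subsequence there are radii $\tau_q$ and holomorphic matrix functions $U(t,z)$ and $D(t)$, for $|t|\le\tau_q$ and $|\im z|\le\varepsilon/2$, such that $\tau_q^{-1}$, $U^{\pm1}$ and $D$ are moderate and
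\[
U(t,z+\alpha)^{-1}M(E_q+t,z)U(t,z)\approx D(t).
\]
\end{prop}

\begin{proof}
In this proof, bounds called moderate hold on $|\im z|\le\varepsilon$, and bounds called negligible hold on $|\im z|\le\varepsilon/2$. By the three lines theorem, a moderate function that is negligible on $\RR$ is negligible. The Laurent coefficients of a moderate function with $|n|\ge cq$ are negligible.

Write $M(z)=M(E_q+t,z)$ and $\widetilde M(z)=M(z-\alpha)$. On bounded holomorphic $r\times r$ matrix functions define
\[
\mathsf Mw(z)=\widetilde M(z)w(z-\alpha),\qquad \mathsf M'\xi(z)=\xi(z+\alpha)M(z).
\]
Then $\int_\TT(\mathsf M'\xi)w=\int_\TT\xi\,\mathsf Mw$. By \eqref{eq:subexp}, for fixed $\rho$ and small $t$ both operators have their spectrum in the interior of
\[
\mathbb A=\{e^{-\rho}\le|\lambda|\le e^\rho\},
\]
and their resolvents on $\partial\mathbb A$ are bounded in terms of $\rho$.

\emph{Step 1: a finite model.} Let $t=0$ and $N=4q$. For $m,m'\in(-2q,2q]$ set
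\[
\mathsf M_N(z)_{m,m'}=e^{-2\pi im'\alpha}\sum_{n\equiv m-m'\ (N)}\widetilde M_ne_n(z).
\]
If $\alpha$ is replaced by $p/q$ in the first factor, the norm of the change is $O(1/q)$. The discrete Fourier transform turns the changed matrix into the shift by $p/q$ on $N^{-1}\ZZ/\ZZ$, followed by multiplication by $\widetilde M(z+\cdot)$. So \eqref{eq:subexp} gives $\|\mathsf M_N(z)^{\pm n_0}\|\le e^{\rho n_0/2}$ for large $q$. Hence the eigenvalues of $\mathsf M_N(z)$ lie inside $\mathbb A$, and its resolvent on $\partial\mathbb A$ is bounded in terms of $\rho$ for $|\im z|\le\varepsilon$.

Translating $z$ by $1/N$ conjugates $\mathsf M_N(z)$ by $\operatorname{diag}(e^{2\pi im/N})$. So the $(m,m')$ entry of the resolvent has only Laurent modes $n\equiv m-m'$ modulo $N$. By Cauchy's estimate, $G(\lambda)=(\mathsf M_N(0)-\lambda)^{-1}$ satisfies
\begin{equation}\label{eq:G}
\|G(\lambda)_{m,m'}\|\le C_\rho\,e^{-2\pi\varepsilon\dist(m-m',N\ZZ)}\qquad(\lambda\in\partial\mathbb A).
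\end{equation}

Let $b$ be the Blaschke product of the disc $|\lambda|<e^\rho$ whose zeros are the $rN$ eigenvalues $\zeta$ of $\mathsf M_N(0)$. Then $bG$ is holomorphic on $\mathbb A$. By the maximum principle, \eqref{eq:G} holds on all of $\mathbb A$ with the extra factor $|b(\lambda)|^{-1}$. If $\lambda\in\mathbb A$ has argument $2\pi\theta$ and $\zeta$ has argument $2\pi\theta_\zeta$, then
\[
-2\log|b(\lambda)|=\sum_\zeta\log\Big(1+\frac{(e^{2\rho}-|\zeta|^2)(e^{2\rho}-|\lambda|^2)}{e^{2\rho}|\lambda-\zeta|^2}\Big)\le\sum_\zeta\log\Big(1+\frac{C\rho^2}{\|\theta-\theta_\zeta\|_\TT^2}\Big).
\]
The right side has integral $O(\rho q)$ over $\theta\in\TT$.

Now let $\rho\to0$ sufficiently slowly as $q\to\infty$. By Markov's inequality there is a set of \emph{good} $\theta$, of measure $1-o(1)$, such that \eqref{eq:G} holds with a moderate constant on the whole radial segment of $\mathbb A$ with argument $2\pi\theta$. By a Neumann series, this bound and the bounds on $\partial\mathbb A$ for $\mathsf M$ and $\mathsf M'$ persist for $|t|\le\tau_q$, with $\tau_q^{-1}$ moderate. Everything below is holomorphic in $t$, and all estimates are uniform in $t$.

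\emph{Step 2: approximate resolvents.} Let $\lambda$ lie on a good segment and let $0\le n<q$. The function
\[
w=\sum_{|j|\le q}G(\lambda)_{n+j,n}\,e_j
\]
is moderate, and we claim that $(e^{-2\pi in\alpha}\mathsf M-\lambda)w\approx I$. For $|j|\le q/2$, compare the $j$-th Laurent coefficient of this relation with the $(n+j,n)$ entry of $(\mathsf M_N(0)-\lambda)G=I$. The terms in which they differ contain either an entry $G_{m',n}$ with $\dist(m'-n,N\ZZ)>q$ or a coefficient $\widetilde M_\ell$ with $|\ell|>2q$, and are negligible. The coefficients with $|j|>q/2$ are negligible since all functions are moderate. This proves the claim.

Hence the equation
\begin{equation}\label{eq:approx}
(\mathsf M-\nu)w(\nu)\approx I
\end{equation}
has a moderate solution, continuous in $\nu$, on the segment with argument $2\pi(\theta+n\alpha)$. Put $\kappa=1/(10r)$, and choose $\theta$ so that $\theta+\ell\kappa/q$ is good for all $0\le\ell\le2/\kappa$. We obtain $O(q)$ segments that cut $\mathbb A$ into sectors $J$ of opening at most $2\pi\kappa/q$. On $\partial\mathbb A$ we let $w(\nu)$ be the exact solution of \eqref{eq:approx}.

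After transposition, $\mathsf M'$ is an operator of the same kind with frequency $-\alpha$. So we also have sectors $J'$ and moderate solutions of $(\mathsf M'-\lambda)\xi(\lambda)\approx I$ on their boundaries. Put
\[
W_J=\frac{-1}{2\pi i}\oint_{\partial J}w(\nu)\,d\nu,\qquad \Xi_{J'}=\frac{-1}{2\pi i}\oint_{\partial J'}\xi(\lambda)\,d\lambda .
\]
The radial parts cancel in the sum over all sectors, so $\sum W_J=\sum\Xi_{J'}=I$. Moreover $\mathsf MW_J\approx\frac{-1}{2\pi i}\oint_{\partial J}\nu w(\nu)\,d\nu$.

\emph{Step 3: products have a single mode.} Since $\mathsf Me_{-n}=e^{2\pi in\alpha}e_{-n}\mathsf M$, the equations for $\xi$ and $w$ give, uniformly in $n$,
\[
(\lambda-e^{2\pi in\alpha}\nu)\,\big(\xi(\lambda)w(\nu)\big)_n\approx e^{2\pi in\alpha}\xi(\lambda)_n-w(\nu)_n .
\]
Let $2\pi\theta_J$ be the argument of the middle of $J$. If $\|n\alpha+\theta_J-\theta_{J'}\|_\TT>2\kappa/q$, then $J'$ and $e^{2\pi in\alpha}J$ are at distance at least $c/q$. Divide by $\lambda-e^{2\pi in\alpha}\nu$ and integrate over $\partial J'\times\partial J$, with or without the weight $\nu$. By Cauchy's theorem, the first term on the right integrates to zero in $\nu$ and the second in $\lambda$.

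So the $n$-th coefficients of $\Xi_{J'}W_J$ and $\Xi_{J'}\mathsf MW_J$ are negligible unless
\begin{equation}\label{eq:mode}
\|n\alpha+\theta_J-\theta_{J'}\|_\TT\le2\kappa/q,\qquad |n|<q/2 .
\end{equation}
For given $J$ and $J'$, at most one $n$ satisfies \eqref{eq:mode}.

\emph{Step 4: the conjugacy.} Expand $\det\sum W_J=1$ by columns and $\det\sum\Xi_{J'}=1$ by rows. We find a matrix $U$ whose $j$-th column is that of some $W_{J_j}$, and a matrix $\Xi$ whose $i$-th row is that of some $\Xi_{J'_i}$, such that $|\det(\Xi U)|\ge(Cq)^{-2r}$ at $t=z=0$.

Pass to a subsequence along which each pair $(i,j)$ is of one of two kinds. Either \eqref{eq:mode} for $(J'_i,J_j)$ has a solution $n_{ij}=o(q)$, or the $(i,j)$ entries of $\Xi U$ and $\Xi\mathsf MU$ are both negligible. The pairs of the first kind are the edges of a bipartite graph. Along a simple cycle, the alternating sum $n$ of the $n_{ij}$ satisfies $n=o(q)$ and $\|n\alpha\|_\TT\le4r\kappa/q<1/(2q)$. So $n=0$. Hence $n_{ij}=a_i-b_j$ on all edges, with integers $a_i,b_j=o(q)$.

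Multiply the $i$-th row of $\Xi$ by $e_{-a_i}$ and the $j$-th column of $U$ by $e_{b_j}$. Both matrices remain moderate, and now
\[
\Xi U\approx\Gamma_0(t),\qquad \Xi\,\mathsf MU\approx\Gamma_1(t),
\]
with $\Gamma_0,\Gamma_1$ independent of $z$. The matrix $\Gamma_0^{-1}$ is moderate at $t=0$. By Cauchy's estimate it is moderate for $|t|\le\tau_q$, once $\tau_q$ is divided by a moderate factor. Thus $U^{-1}\approx\Gamma_0^{-1}\Xi$ and $U^{-1}\mathsf MU\approx\Gamma_0^{-1}\Gamma_1=:D$.
\end{proof}

\subsection{Absence of singular spectrum}
Let $\mathcal E_q$ be the set of real $E$ such that
\[
\|\mathsf P(E+i\eta)-\mathsf P(E+ie^{-q})\|>1/q\quad\text{for some }\eta\in[e^{-q'},e^{-q}].
\]

\begin{prop}\label{prop:bad}
For all large $q$, every point of $K$ is the centre of an interval $\mathcal I$ with $|\mathcal I|\le1$ and $\mu(\mathcal E_q\cap\mathcal I)\le|\mathcal I|/q$.
\end{prop}

\begin{proof}
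Suppose that this fails at $E_q\in K$ for infinitely many $q$. Apply Proposition \ref{prop:AR}, and let its error be at most $e^{-cq}$, with $c\le1$. Below, exponents denoted by $C$ depend only on $r$. Fix $\gamma>0$ so small that all products $C\gamma$ that occur are less than $c/10$. Put
\[
\sigma=e^{-\gamma q},\qquad \tau=\sigma^{1/(2r)},\qquad \mathcal I=[E_q-\tau,E_q+\tau],\qquad Q=(q')^2 .
\]
Since $\beta(\alpha)=0$, the number $Q$ is moderate. For $|t|\le2\tau$ we may replace $D(t)$ by a Taylor polynomial of a degree independent of $q$, at the cost of a further error $e^{-cq}$. In the frame $U$ the central cocycle is then $D(t)+F(t,z)$, with $\|F\|\le2e^{-cq}$.

\emph{Step 1: a H\"older estimate.} Let $t=t_0+i\sigma$ with $t_0\in[-\tau,\tau]$. On the central bundle, $T_{E_q+t}$ is moderately conjugate to the shift with weights $D+F$. By \eqref{eq:res} and a Neumann series,
\begin{equation}\label{eq:Dres}
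\|(\lambda-D(t))^{-1}\|\le e^{o(q)}\sigma^{-1}\qquad(|\lambda|=1).
\end{equation}
Let $\Pi(t)$ be the Riesz projection of $D(t)$ for the unit disc. The resolvent identity gives
\begin{equation}\label{eq:top}
\mathsf P(E_q+t)\approx P^s+U\Pi(t)U^{-1}P^c ,
\end{equation}
where the right side acts by multiplication along the orbit of $x$.

Cramer's rule also bounds the left side of \eqref{eq:Dres} by $e^{o(q)}\dist(\lambda,\Spec D)^{-r}$. Integrating the smaller of the two bounds over the circle gives $\|\Pi(t)\|\le e^{o(q)}\sigma^{-1+1/r}$. By \eqref{eq:borel},
\begin{equation}\label{eq:holder}
\mu([E-\sigma,E+\sigma])\le e^{o(q)}\sigma^{1/r}\qquad(E\in\mathcal I).
\end{equation}

\emph{Step 2: removing resonances.} For $|n|\le Q$, let $\chi_n$ be the characteristic polynomial of the map
\[
Y\mapsto D(t)Y-e^{2\pi in\alpha}YD(t).
\]
Its roots are the numbers $\lambda-e^{2\pi in\alpha}\lambda'$ with $\lambda,\lambda'\in\Spec D(t)$. Its coefficients are polynomials in $t$ of bounded degree. Let $\mathcal N$ be the set of zeros of all those coefficients which do not vanish identically. It has $O(Q)$ elements. By \eqref{eq:holder}, the energies $E_q+t_0\in\mathcal I$ with $\dist(t_0,\mathcal N)\le4\sigma$ have total mass at most
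\[
e^{o(q)}\sigma^{1/r}=e^{o(q)}\tau^2\le|\mathcal I|/q .
\]
To reach a contradiction, it remains to show that every other $E_q+t_0\in\mathcal I$ lies outside $\mathcal E_q$.

Fix such a $t_0$ and let $\Delta=\{|t-t_0|\le2\sigma\}$. On $\Delta$, the modulus of each coefficient of $\chi_n$ varies by a bounded factor. So do the moduli of the roots, listed in decreasing order. Indeed, if $x_i$ are the roots of a polynomial $\sum a_jX^j$, $a_{r^2}=1$, then $\prod_i\max(s,|x_i|)$ is comparable to $\max_j|a_j|s^j$ for all $s>0$. In logarithmic coordinates this product is convex with integer slopes, so a bounded change moves its break points by a bounded amount. It follows that along any path in $\Delta$, the modulus of a continuously chosen root can drop only by a bounded factor.

At $t_0+i\sigma$, divide the eigenvalues of $D$ into those inside and those outside the unit circle. By \eqref{eq:Dres}, all of them are at distance at least $\sigma e^{-o(q)}$ from the circle. Continue the two groups along paths in $\Delta$. The preceding paragraph gives
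\begin{equation}\label{eq:nonres}
|\lambda-e^{2\pi in\alpha}\lambda'|\ge\sigma^2\qquad(t\in\Delta,\ |n|\le Q)
\end{equation}
whenever $\lambda$ and $\lambda'$ lie in different groups. The case $n=0$ shows that the groups never meet. Hence $\Pi$ continues holomorphically to $\Delta$ as a spectral projection of $D(t)$, and $\|\Pi(t)\|\le\sigma^{-C}$.

\emph{Step 3: an almost invariant projection.} We perform one KAM step in the spirit of \cite{E92}, using the Banach algebra norm $\sum\|f_n\|e^{\pi\varepsilon|n|/2}$. In this norm $\|F\|=O(e^{-cq})$. Consider trigonometric polynomials $Y$ of degree at most $Q$ that are off-diagonal with respect to $\Pi(t)$. By \eqref{eq:nonres} and Cramer's rule, the map $Y\mapsto DY-Y(\cdot+\alpha)D$ on this space has an inverse of norm at most $\sigma^{-C}$.

The contraction principle therefore gives such a $Y$, holomorphic in $t\in\Delta$, with $\|Y\|\le\sigma^{-C}e^{-cq}$, for which the off-diagonal part of
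\[
(I+Y(\cdot+\alpha))^{-1}(D+F)(I+Y)
\]
has no modes with $|n|\le Q$. On $\RR$ this off-diagonal part is at most $\sigma^{-C}e^{-\pi\varepsilon Q/2}$. Let $\widetilde{\mathsf P}(t)$ be multiplication by the projection
\[
P^s+U(I+Y)\Pi(I+Y)^{-1}U^{-1}P^c .
\]
It is holomorphic on $\Delta$ and satisfies
\[
\|\widetilde{\mathsf P}(t)\|\le\sigma^{-C},\qquad \|[T_{E_q+t},\widetilde{\mathsf P}(t)]\|\le e^{-\varepsilon Q}.
\]

\emph{Step 4: comparison.} For $e^{-q'}\le\eta\le\sigma$ and $t=t_0+i\eta$, write $\mathsf P=\mathsf P(E_q+t)$, $\widetilde{\mathsf P}=\widetilde{\mathsf P}(t)$ and $Z=\mathsf P-\widetilde{\mathsf P}$. The Riesz formula and \eqref{eq:res} give $\|[\mathsf P,\widetilde{\mathsf P}]\|=O(\eta^{-2}e^{-\varepsilon Q})$. Any two idempotents satisfy
\[
Z^3-Z=(\mathsf P+\widetilde{\mathsf P}-1)[\mathsf P,\widetilde{\mathsf P}] .
\]
Since $Q=(q')^2$, we obtain $\|Z\|\le\|Z\|^3+e^{-q}$. In particular $\|Z\|\ne1/2$. At $\eta=\sigma$, $Z$ is negligible by \eqref{eq:top}. By continuity in $\eta$, we conclude that $\|Z\|\le2e^{-q}$ on the whole range.

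Finally, Cauchy's estimate on $\Delta$ shows that $\widetilde{\mathsf P}(t_0+i\eta)$ varies by at most $\sigma^{-C-1}e^{-q}$ for $0\le\eta\le e^{-q}$. Hence $E_q+t_0\notin\mathcal E_q$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:AC}]
Cover $K$ by finitely many intervals from Proposition \ref{prop:bad}, with no point in more than two of them. This gives $\mu(\mathcal E_q\cap K)=O(1/q)$. The denominators grow exponentially, so $\sum1/q<\infty$. By the Borel--Cantelli lemma, $\mu$-almost every $E\in K$ lies in only finitely many $\mathcal E_q$.

For such $E$, summing over consecutive denominators shows that $\mathsf P(E+i\eta)$ stays bounded as $\eta\downarrow0$. By \eqref{eq:borel}, so does the Borel transform of $\mu$. The singular part of $\mu$ is carried by the points where this transform tends to infinity. It therefore gives no mass to $K$.
\end{proof}

\section{Metal/insulator transitions for typical potentials}\label{sec:MIT}

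For the supercritical energies we use the theorem of Han and Schlag \cite{HS2}. It gives, for every $V\in\mathcal V$, for almost every $\alpha$ and almost every $x$, Anderson localization on the set $\{E:L_d(V-E,0)>0\}$. That is, the spectrum there is pure point with exponentially decaying eigenfunctions.

\begin{theo}\label{theo:dich}
Let $\mathbb P$ be a Gaussian measure of full support on $\mathcal V$. For $\mathbb P$-almost every $V$, almost every $\alpha$ and almost every $x$, the spectrum of \eqref{eq:H} is a disjoint union
\[
\Sigma=\Sigma_{\mathrm{sub}}\cup\Sigma_{\mathrm{sup}}\cup\Sigma_{\mathrm{crit}}
\]
with the following properties.
\begin{enumerate}
\item $\Sigma_{\mathrm{sub}}$ is relatively open, and the spectrum of $H$ on it is purely AC.
\item $\Sigma_{\mathrm{sup}}$ is relatively open, and $H$ exhibits Anderson localization on it.
\item $\Sigma_{\mathrm{crit}}$ is compact and at most countable, and it has spectral measure zero.
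\end{enumerate}
In particular, $H$ has no singular continuous spectrum.
\end{theo}

\begin{proof}
Take the three sets from Definition \ref{def:regimes}. The first two are relatively open by Lemma \ref{lem:open} and (A1). Part (1) is Theorem \ref{theo:AC}, and part (2) is the theorem of \cite{HS2}.

The set of triples $(\alpha,V,E)$ with $E$ critical is Borel. So the set of pairs $(\alpha,V)$ with uncountably many critical energies is analytic \cite[Theorem 29.19]{Ke}, hence measurable. By Theorem \ref{theo:crit} and Fubini's theorem it is null. Finally, since all eigenspaces have dimension at most $2d$, ergodicity implies that a fixed energy is an eigenvalue only for a null set of phases. This gives (3).
\end{proof}

\begin{rem}
The exceptional set cannot be dropped. Take $B=I_2$ and $V=\operatorname{diag}(0,2\lambda\cos2\pi x)$ with $\lambda>1$. At each of the uncountably many energies in $[-2,2]$ that belong to the spectrum of the almost Mathieu summand, the LEs are $0,0$ and $\pm(\log\lambda+2\pi|y|)$. All these energies are critical, and for typical $\alpha$ and $x$ the AC and point spectra overlap there. Theorem \ref{theo:dich} shows that neither such an overlap nor a phase of singular continuous spectrum, as found numerically in \cite{LCGG}, survives a typical Hermitian perturbation.
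\end{rem}

\begin{rem}
If $V$ is close to a constant, the proof of Lemma \ref{lem:open} and compactness of the energy range show that all $L^j$ are affine near $y=0$. By (A3), energies with $L_d>0$ then lie outside $\Sigma$, so all of $\Sigma$ is subcritical. Theorem \ref{theo:AC} thus applies to the Dirac--Harper model at weak coupling. If its frequency satisfies $\beta=0$, its spectrum is purely AC for every phase. In \cite{BGW} it was shown, for Diophantine frequencies, that the AC part is nonempty.
\end{rem}

\begin{rem}
If $B$ and $V$ are real, then $L_j=-L_{2d+1-j}$ at every height. When all central LEs have slope zero, the function \eqref{eq:delta} therefore vanishes on all real potentials near $V_0$. This is why Theorem \ref{theo:crit} needs Hermitian perturbations. Whether the dichotomy is also typical among real symmetric potentials is not decided here.
\end{rem}

\end{document}
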